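\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}
\usepackage[left=3.2cm,right=3.2cm,bottom=3cm,top=3cm]{geometry}

\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{qst}[thm]{Question}

\newcommand{\N}{\mathbf{N}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\mcA}{\mathcal{A}}
\newcommand{\mcI}{\mathcal{I}}
\newcommand{\mcQ}{\mathcal{Q}}
\newcommand{\mcS}{\mathcal{S}}
\newcommand{\mcU}{\mathcal{U}}
\newcommand{\mcZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sub}{\subseteq}
\newcommand{\nm}[1]{\| #1 \|}
\newcommand{\set}[1]{\{ #1 \}}
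\newcommand{\ip}[1]{\langle #1 \rangle}
\newcommand{\Tr}{\mathrm{Tr}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\rk}{rk}

\title[Double limits and embeddings into reflexive spaces]{Double limits, well-founded trees, and coarse embeddings into reflexive Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We construct a separable Banach space with the Schur property and Kalton's property~$\mcQ$ that does not embed coarsely into any reflexive space, and whose unit ball does not embed uniformly into any. This answers a question of Baudier and Lancien. We also show that property~$\mcQ$ cannot be repaired: neither a coanalytic condition nor the exclusion of countably many test spaces characterizes embeddability into reflexive spaces, even among separable Schur spaces. Both results come from a family of spaces indexed by trees, in which a space is embeddable exactly when its tree has an infinite branch.
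\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper is concerned with the metric spaces that embed, coarsely or uniformly, into reflexive Banach spaces. They form a large class. Recall that a metric is \emph{stable}, in the sense of Krivine and Maurey~\cite{KM}, if
\[
  \lim_i \lim_j d(x_i, y_j) = \lim_j \lim_i d(x_i, y_j)
\]
for all bounded sequences for which both sides exist. Kalton~\cite{Kal07} proved that every stable metric space belongs to the class. In the same paper he settled an old problem by showing that $c_0$ does not. His proof isolates a concentration property of maps defined on a sequence of graphs.

Let $[L]^k$ denote the set of $k$-element subsets of $L \sub \N$. The \emph{interlacing graph} on $[\N]^k$ joins two distinct sets if they can be written as $\set{n_1 < \dots < n_k}$ and $\set{m_1 < \dots < m_k}$ with $n_1 \leq m_1 \leq n_2 \leq \dots \leq n_k \leq m_k$. We give $[\N]^k$ the graph distance, which is bounded.

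\begin{dfn}
  A metric space $M$ has \emph{property $\mcQ$} if there is a constant $C$ such that for every $k$ and every Lipschitz map $f \colon [\N]^k \to M$, some infinite $L \sub \N$ satisfies $\diam f([L]^k) \leq C \Lip(f)$.
\end{dfn}

A Banach space has property~$\mcQ$ if it embeds coarsely into a reflexive space, or if its unit ball does so uniformly. Kalton obtained converses in two situations. A space with the alternating Banach--Saks property and property~$\mcQ$ is reflexive. The unit ball of a separable Banach lattice embeds uniformly into a reflexive space as soon as the lattice does not contain $c_0$. Property~$\mcQ$ has since become the standard test for embeddability. Baudier~\cite{Bau} introduced a second candidate, upper stability, but Baudier, Schlumprecht, and Zs\'ak~\cite{BSZ} showed that it follows from property~$\mcQ$. Non-reflexive spaces with property~$\mcQ$ include a quasi-reflexive variant of James' space from~\cite{Kal07} and the $\mathcal{L}_\infty$-spaces recently studied by Su\'arez~\cite{Sua}.

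In their monograph, Baudier and Lancien ask whether every metric space with property~$\mcQ$ embeds coarsely into a reflexive Banach space \cite[Problem~33]{BL}. Our first result is a negative answer, which holds even for Banach spaces (cf.\ Section~\ref{sec:example}).

\begin{thm}
  \label{th:I:Q}
  There is a separable Banach space $X$ with property~$\mcQ$ such that $X$ does not embed coarsely, and its unit ball does not embed uniformly, into any reflexive Banach space or any stable metric space. One can take $X$ to be an $\ell_1$-sum of renormings of $\ell_1$. In particular, $X$ has the Schur property.
\end{thm}

One may then hope for a stronger condition of the same kind, based on other graphs or on longer sequences of integers. We show that there is none. The reason is the following dichotomy (cf.\ Propositions~\ref{p:ill-founded} and~\ref{p:well-founded}, and Lemma~\ref{l:Borel}).

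\begin{thm}
  \label{th:I:dichotomy}
  One can associate, in a Borel way, to every tree $T$ on $\N$ an $\ell_1$-sum $X_T$ of renormings of $\ell_1$ so that the following hold:
  \begin{enumerate}
  \item if $T$ has an infinite branch, then $X_T$ is $4$-isomorphic to a subspace of an $\ell_1$-sum of finite-dimensional spaces, and so it embeds coarsely and uniformly into a reflexive space;
  \item if $T$ is well-founded, then $X_T$ does not embed coarsely, and its unit ball does not embed uniformly, into any reflexive Banach space or any stable metric space.
  \end{enumerate}
\end{thm}

It follows that no coanalytic property characterizes coarse or uniform embeddability into reflexive spaces (Theorem~\ref{th:coanalytic}). Property~$\mcQ$ is coanalytic, and so is the absence of coarse copies of given separable spaces. In particular, we have the following (see Section~\ref{sec:dst} for the proof).

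\begin{cor}
  \label{c:I:test-spaces}
  Let $\mcZ_1, \mcZ_2, \dots$ be countable families of separable metric spaces, none of which embeds equi-coarsely into a reflexive Banach space. Then there is a separable Schur space with property~$\mcQ$ that does not embed coarsely into any reflexive space, and into which no $\mcZ_i$ embeds equi-coarsely.
\end{cor}

Our starting point is the method of Ben Yaacov and Tsankov~\cite{BT}. Through Grothendieck's double limit criterion~\cite{Gro}, they identify stability with weak compactness and regard a stable formula as a separately continuous function of two types. They then compute weakly almost periodic compactifications by showing that such a function cannot detect certain elementary changes in the relative position of two tuples. For metric spaces, the corresponding permutations of finitely many limits go back to Raynaud~\cite{Ray} and Kalton~\cite{Kal07}, and property~$\mcQ$ records what they give. We apply separate continuity along an arbitrary well-founded tree instead. The spaces $X_T$ are designed so that an obstruction appears once the number of permuted limits is allowed to outgrow $T$. If $T$ has a branch, this never happens, and the branch splits $X_T$ into finite-dimensional pieces.

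Several other ingredients are borrowed. The distance~\eqref{eq:D} is a variation norm in the manner of James~\cite{Jam}. Lemma~\ref{l:rule} is a form of Pt\'ak's lemma~\cite{Pta}, proved with the repeated averages of Argyros, Mercourakis, and Tsarpalias~\cite{AMT}. Motakis and Schlumprecht~\cite{MS} used transfinite families of metric spaces to give a bi-Lipschitz characterization of reflexivity. The decomposition of Lipschitz-free spaces by partitions of unity appears in Kalton~\cite{Kal04}. The use of trees to rule out characterizations and universal objects is due to Bourgain~\cite{Bou} and Bossard~\cite{Bos}; for its role in coarse geometry, see~\cite{BLMS}.

The plan of the paper is as follows. Section~\ref{sec:stability} recalls what we need about stability and proves the principle for exchanging limits along a tree. In Section~\ref{sec:spaces}, we define the spaces $X_T$ and treat trees with a branch. Well-founded trees are the subject of Section~\ref{sec:well-founded}. In Section~\ref{sec:dst}, we complete the proof of Theorem~\ref{th:I:dichotomy} and draw its descriptive set-theoretic consequences. Section~\ref{sec:example} shows that the Schreier tree gives an explicit space as in Theorem~\ref{th:I:Q}.

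\section{Stability and weak compactness}
\label{sec:stability}

\subsection{Embeddings and double limits}
All Banach spaces are real, and $\N = \set{1, 2, \dots}$. Intervals such as $[1, n]$ or $(n, \infty)$ are taken in $\N$ whenever they are used as sets of integers. For a map $F$ between metric spaces, let
\[
  \omega_F(t) = \sup \set{d(Fx, Fy) : d(x, y) \leq t}, \qquad
  \kappa_F(t) = \inf \set{d(Fx, Fy) : d(x, y) \geq t}.
\]
The map is a \emph{coarse embedding} if $\omega_F$ is finite and $\kappa_F(t) \to \infty$ as $t \to \infty$. It is a \emph{uniform embedding} if $\omega_F(t) \to 0$ as $t \to 0$ and $\kappa_F(t) > 0$ for $t > 0$. A family of spaces embeds \emph{equi-coarsely} into $X$ if its members admit maps into $X$ for which $\sup_F \omega_F$ is finite and $\inf_F \kappa_F$ tends to infinity.

We will use the following two theorems.

\begin{thm}[Grothendieck {\cite[Th\'eor\`eme~6]{Gro}}]
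  \label{th:Grothendieck}
  A bounded set $A \sub \ell_\infty(B)$ is relatively weakly compact if and only if $\lim_i \lim_j f_i(b_j) = \lim_j \lim_i f_i(b_j)$ for all sequences $(f_i)$ in $A$ and $(b_j)$ in $B$ for which both sides exist.
\end{thm}

\begin{thm}[Kalton {\cite[Theorem~2.1 and Corollary~4.3]{Kal07}}]
  \label{th:Kalton}
  Every stable metric space admits a map into a reflexive Banach space that is both a coarse and a uniform embedding. A Banach space whose unit ball embeds uniformly into a reflexive space has property~$\mcQ$.
\end{thm}

If $B$ is a bounded subset of a stable metric space, then by Theorem~\ref{th:Grothendieck}, the isometric embedding $B \to \ell_\infty(B)$, $z \mapsto d(z, \cdot)$ has relatively weakly compact range. This will allow us to handle stable and reflexive targets together. The next lemma is well known.

\begin{lem}
  \label{l:l1-stable}
  An $\ell_1$-sum of a sequence of finite-dimensional spaces is stable.
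\end{lem}
\begin{proof}
  Let $(x_i)$ and $(y_j)$ be bounded. After passing to subsequences, they converge coordinatewise to elements $x$ and $y$ of the space, with $\nm{x_i - x} \to \alpha$ and $\nm{y_j - y} \to \beta$. If $(u_i)$ is bounded and coordinatewise null, then $\nm{z + u_i} - \nm{u_i} \to \nm{z}$ for every $z$. Hence both iterated limits of $\nm{x_i - y_j}$ equal $\nm{x - y} + \alpha + \beta$.
\end{proof}

\subsection{Exchanging limits along a tree}
We identify a subset of $\N$ with its increasing enumeration. A \emph{tree} is a non-empty family of finite subsets of $\N$, called \emph{nodes}, that is closed under initial segments. Passing to partial sums identifies the usual trees of finite sequences with these. A \emph{leaf} is a node that is not a proper initial segment of another node. A \emph{branch} is an infinite set all of whose finite initial segments are nodes, and a tree is \emph{well-founded} if it has no branch.

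\begin{dfn}
  A \emph{scheme} in a set $M$ consists of a well-founded tree $S$ and a point $x_s \in M$ for each leaf $s$. We require that if $s \in S$ is not a leaf, then $s \cup \set{n} \in S$ for all sufficiently large $n$.

  A \emph{schedule} designates, for each pair $(s, s') \in S^2$ that is not a pair of leaves, one of the two coordinates, which must not be a leaf. A \emph{play} starts from $(\emptyset, \emptyset)$. At each step, it extends the designated node, within $S$, by one integer larger than all those used so far in either node. As $S$ is well-founded, every play ends with a pair of leaves, called an \emph{outcome} of the schedule.
\end{dfn}

Fix once and for all a non-principal ultrafilter $\mcU$ on $\N$. A scheme determines points $p_s$ of the Stone--\v{C}ech compactification $\beta M$ by well-founded recursion:
\[
  p_s = x_s \quad \text{if $s$ is a leaf}, \qquad
  p_s = \lim_{n \to \mcU} p_{s \cup \set{n}} \quad \text{otherwise}.
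\]
By induction, the ultrafilter $p_s$ contains the set of all $x_{s'}$ for which $s'$ is a leaf extending $s$. So, if $\emptyset$ is not a leaf, then
\begin{equation}
  \label{eq:escape}
  \set{x_s : s \text{ is a leaf and } \min s > n} \in p_\emptyset \qquad \text{for every } n.
\end{equation}

\begin{prp}
  \label{p:exchange}
  Let $Y$ be a Banach space and let $f \colon M \to Y$ have relatively weakly compact range. Fix a scheme in $M$ and a schedule, and suppose that $\nm{f(x_s) - f(x_{s'})} \leq \delta$ for every outcome $(s, s')$. Then there is $v \in Y$ such that $\lim_{x \to p_\emptyset} \nm{f(x) - v} \leq \delta$.
\end{prp}
\begin{proof}
  Extend $f$ to a weakly continuous map $\beta M \to Y$ and let $v = f(p_\emptyset)$. For $x \in M$, choose $\varphi(x)$ in the unit ball of $Y^*$ with $\ip{\varphi(x), f(x) - v} = \nm{f(x) - v}$. Extend $\varphi$ to a weak$^*$ continuous map on $\beta M$, and define
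  \[
    K(p, q) = \lim_{x \to p} \ip{\varphi(x), f(x)} - \ip{\varphi(p), f(q)} \qquad (p, q \in \beta M).
  \]
  The function $K$ is separately continuous. It satisfies $K(x, y) \leq \nm{f(x) - f(y)}$ for $x, y \in M$, and $K(p_\emptyset, p_\emptyset) = \lim_{x \to p_\emptyset} \nm{f(x) - v}$.

  Let $\eta > 0$. We construct a play. Suppose that before step $l$ we are at $(s, s')$ and that the first coordinate is designated. Since $K(p_s, p_{s'}) = \lim_{n \to \mcU} K(p_{s \cup \set{n}}, p_{s'})$, there is a legal move that changes the value of $K$ by less than $2^{-l} \eta$. The same is true if the second coordinate is designated. The outcome $(s, s')$ of this play satisfies $K(p_\emptyset, p_\emptyset) \leq K(x_s, x_{s'}) + \eta \leq \delta + \eta$.
\end{proof}

\section{\texorpdfstring{The spaces $X_T$}{The spaces XT}}
\label{sec:spaces}

\subsection{The construction}
Let $\Tr$ be the compact space of all trees that contain every singleton. Adding the singletons to a tree does not affect the existence of a branch, so it is enough to define $X_T$ for $T \in \Tr$. Fix such a tree.

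For $t = \set{t_1 < t_2 < \cdots} \sub \N$, let $\mcI(t)$ be the partition of $\N$ into the intervals $[1, t_1]$, $(t_1, t_2]$, and so on. If $t$ is finite, the last of them is unbounded. Let $P$ be the countable set of finitely supported probability measures on $\N$ with rational values. For $a, b \in P$, define
\begin{equation}
  \label{eq:D}
  D_T(a, b) = \sup_{t \in T} \sum_{I \in \mcI(t)} |a(I) - b(I)|.
\end{equation}
Because $T$ contains the singletons, $D_T$ is a metric. It is bounded by $2$, and
\begin{equation}
  \label{eq:far}
  D_T(a, b) = 2 \qquad \text{if } \max \supp a < \min \supp b.
\end{equation}

Fix a bijection $h \colon P \to \N$, independent of $T$. For $j \geq 1$, let
\[
  M_j = \set{(x_1, \dots, x_j) \in P^j : h(x_i) < \min \supp x_{i+1} \text{ for all } i < j}.
\]
The point of this definition is that each entry leaves finitely many possibilities for the preceding one. Therefore
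\begin{equation}
  \label{eq:finite}
  \set{x \in M_j : h(x_j) \leq n} \quad \text{is finite for all } j, n.
\end{equation}
Equip $M_j$ with the metric $d_j(x, y) = \max_{i \leq j} D_T(x_i, y_i)$, and $\ell_1(M_j)$ with the norm
\[
  |\mu|_j = \sup \Big\{ \sum_x \psi(x) \mu(x) : \psi \colon M_j \to [-1, 1] \text{ is $1$-Lipschitz for } d_j \Big\}.
\]
Write $e_x$ for the unit vectors. We have $|\mu|_j \leq \nm{\mu}_1$, and the function $\psi = d_j(\cdot, y) - 1$ shows that $|e_x - e_y|_j = d_j(x, y)$.

For $x \in M_r$ and $j < r$, let $x|j = (x_1, \dots, x_j)$, and let $\pi_j \colon \ell_1(M_r) \to \ell_1(M_j)$ be the operator given by $\pi_j e_x = e_{x|j}$.

\begin{dfn}
  For $r \geq 2$, let $X_{T, r}$ be the space $\ell_1(M_r)$ with the norm
  \[
    \nm{\mu} = \sum_{j=1}^{r-1} 2^{-j} |\pi_j \mu|_j + 2^{-r} \nm{\mu}_1.
  \]
  Let $X_T$ be the $\ell_1$-sum of the spaces $X_{T, r}$, $r \geq 2$.
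\end{dfn}

As $2^{-r} \nm{\mu}_1 \leq \nm{\mu} \leq \nm{\mu}_1$, each $X_{T, r}$ is a renorming of $\ell_1$. The Schur property passes to $\ell_1$-sums, so $X_T$ has it. The vectors $e_x$, $x \in M_r$, lie in the unit ball of $X_{T, r}$, and for $x \neq y$,
\begin{equation}
  \label{eq:distance}
  \nm{e_x - e_y} = \sum_{j=1}^{r-1} 2^{-j} \max_{i \leq j} D_T(x_i, y_i) + 2^{1-r}.
\end{equation}

\subsection{A decomposition into finite-dimensional pieces}
The idea is to use the measure $x_{j+1}$ as a partition of unity for the $j$-th term of the norm. Fix $r \geq 2$. Let $Y_r$ be the completion of $\ell_1(M_1) \oplus \dots \oplus \ell_1(M_r)$ for the norm
\[
  \nm{(\mu_1, \dots, \mu_r)} = \sum_{j=1}^{r-1} 2^{-j} |\mu_j|_j + 2^{-r} \nm{\mu_r}_1.
\]
For $I \sub \N$, define $\Lambda_I = (\Lambda_{I, 1}, \dots, \Lambda_{I, r}) \colon X_{T, r} \to Y_r$ by
\[
  \Lambda_{I, j} e_x = x_{j+1}(I) \, e_{x|j} \quad (j < r), \qquad
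  \Lambda_{I, r} e_x = \mathbf{1}_I(h(x_r)) \, e_x.
\]

\begin{lem}
  \label{l:decomposition}
  Let $\mu \in X_{T, r}$.
  \begin{enumerate}
  \item \label{i:dec:1} $\sum_n \nm{\Lambda_{\set{n}} \mu} \leq \nm{\mu}_1$ and $\Lambda_I \mu = \sum_{n \in I} \Lambda_{\set{n}} \mu$. Moreover, $\nm{\Lambda_\N \mu} = \nm{\mu}$.
  \item \label{i:dec:2} If $I$ is finite, then $\Lambda_I$ has finite rank.
  \item \label{i:dec:3} If $t$ is a node or a branch of $T$, then
    \[
      \nm{\mu} \leq \sum_{I \in \mcI(t)} \nm{\Lambda_I \mu} \leq 4 \nm{\mu}.
    \]
  \end{enumerate}
\end{lem}
\begin{proof}
  (\ref{i:dec:1}). Each $x_{j+1}$ is a probability measure, so $\sum_n \nm{\Lambda_{\set{n}, j} \mu}_1 \leq \nm{\mu}_1$ for every $j \leq r$. This gives the first two assertions. The third holds because $\Lambda_\N \mu = (\pi_1 \mu, \dots, \pi_{r-1} \mu, \mu)$.

  (\ref{i:dec:2}). If $j < r$ and $x_{j+1}(I) \neq 0$, then $h(x_j) < \max I$. Now apply~\eqref{eq:finite}, which also takes care of $j = r$.

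  (\ref{i:dec:3}). The first inequality follows from (\ref{i:dec:1}). For the second, observe that
  \[
    \sum_{I \in \mcI(t)} |a(I) - b(I)| \leq D_T(a, b) \qquad (a, b \in P).
  \]
  For a node this is the definition. For a branch, use an initial segment that reaches past the supports of $a$ and $b$.

  Let $j \leq r - 2$ and, for each $I \in \mcI(t)$, let $\psi_I \colon M_j \to [-1, 1]$ be $1$-Lipschitz. Define $\Psi \colon M_{j+1} \to [-1, 1]$ by $\Psi(x) = \sum_I x_{j+1}(I) \psi_I(x|j)$. Then
  \begin{align*}
    |\Psi(x) - \Psi(y)|
    &\leq \sum_I |x_{j+1}(I) - y_{j+1}(I)| + \sum_I y_{j+1}(I) \, \big| \psi_I(x|j) - \psi_I(y|j) \big| \\
    &\leq 2 d_{j+1}(x, y).
  \end{align*}
  Hence $\sum_I \ip{\psi_I, \Lambda_{I, j} \mu} = \ip{\Psi, \pi_{j+1} \mu} \leq 2 |\pi_{j+1} \mu|_{j+1}$. Taking the supremum over the $\psi_I$, we get
  \[
    \sum_I |\Lambda_{I, j} \mu|_j \leq 2 |\pi_{j+1} \mu|_{j+1}.
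  \]
  For $j = r - 1$ and $j = r$, we use the bound $\sum_I \nm{\Lambda_{I, j} \mu}_1 \leq \nm{\mu}_1$ instead. Altogether,
  \[
    \sum_I \nm{\Lambda_I \mu} \leq 4 \sum_{j=2}^{r-1} 2^{-j} |\pi_j \mu|_j + 3 \cdot 2^{-r} \nm{\mu}_1 \leq 4 \nm{\mu}. \qedhere
  \]
\end{proof}

\begin{prp}
  \label{p:ill-founded}
  If $T$ has a branch, then $X_T$ is $4$-isomorphic to a subspace of an $\ell_1$-sum of finite-dimensional spaces. In particular, it embeds coarsely and uniformly into a reflexive space.
\end{prp}
\begin{proof}
  If $t$ is a branch, then all the intervals in $\mcI(t)$ are finite. By Lemma~\ref{l:decomposition}, the map $\mu \mapsto (\Lambda_I \mu)_{I \in \mcI(t)}$ is a $4$-isomorphic embedding of $X_{T, r}$ into the $\ell_1$-sum of the finite-dimensional spaces $\Lambda_I(X_{T, r})$. Take the $\ell_1$-sum over $r$. The last assertion follows from Lemma~\ref{l:l1-stable} and Theorem~\ref{th:Kalton}.
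\end{proof}

\section{Well-founded trees and non-embeddability}
\label{sec:well-founded}

We now build a scheme in $M_r$ and a schedule whose outcomes are very close in $X_{T, r}$. The measures involved must be spread so thinly that no node of $T$ can tell two interleaved ones apart. Their weights must also be revealed one at a time, so that the schedule can use them.

\begin{dfn}
  A \emph{rule} consists of a well-founded tree $R$ and a positive rational number $w(s)$ for each non-empty $s \in R$, subject to two conditions. First, if $s \in R$ is not a leaf, then $s \cup \set{n} \in R$ for every $n$ larger than the elements of $s$. Second, for every leaf $s = \set{n_1 < \dots < n_k}$, the measure $a_s$ that gives $n_i$ the mass $w(\set{n_1, \dots, n_i})$ is a probability measure.
\end{dfn}

Thus a rule reads increasing integers, gives a mass to each as it is read, and stops when the total reaches $1$. The \emph{trivial} rule gives mass $1$ to the first integer.

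For a well-founded tree $\mcA$ and $\set{i} \in \mcA$, let $\mcA_i = \set{F \sub (i, \infty) : \set{i} \cup F \in \mcA}$. The rank of $\mcA$ is defined by $\rk \mcA = \sup_i (\rk \mcA_i + 1)$. By induction, the rank of a finite union of well-founded trees is the maximum of their ranks. A tree is \emph{hereditary} if it is closed under subsets.

\begin{lem}
  \label{l:rule}
  For every hereditary well-founded tree $\mcA$ and every $\eps > 0$, there is a rule such that $a_s(F) \leq \eps$ for all leaves $s$ and all $F \in \mcA$.
\end{lem}
\begin{proof}
  We argue by induction on $\rk \mcA$, for all $\eps$ at once. If $\mcA = \set{\emptyset}$, the trivial rule works. Otherwise, let $\mcA^n$ be the union of $\set{\emptyset}$ and the trees $\mcA_i$ with $i \leq n$ and $\set{i} \in \mcA$. It is hereditary and has smaller rank than $\mcA$.

  Choose $m \geq 2/\eps$. The new rule runs $m$ rules one after another and divides all masses by $m$. The first is the trivial rule. If one of them has just stopped at the integer $n$, the next is the rule given by the induction hypothesis for $\mcA^n$ and $\eps/2$. At a leaf $s$, we obtain $a_s = \frac{1}{m} (a^1 + \dots + a^m)$, where the $a^l$ are probability measures with successive supports.

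  Let $F \in \mcA$ meet $s$. Let $i = \min (F \cap s)$, say $i \in \supp a^{l_0}$. If $l > l_0$ and $n = \max \supp a^{l-1}$, then $F \cap \supp a^l \in \mcA_i \sub \mcA^n$, so $a^l(F) \leq \eps/2$. Hence $a_s(F) \leq 1/m + \eps/2 \leq \eps$.
\end{proof}

\begin{lem}
  \label{l:near}
  Let $T \in \Tr$ be well-founded, and let $r \geq 2$ and $\eps > 0$. There are a scheme in $M_r$ and a schedule with the following properties:
  \begin{enumerate}
  \item \label{i:near:1} $\emptyset$ is not a leaf, and the first entry of $x_s$ is supported in $s$ for every leaf $s$;
  \item \label{i:near:2} if $(s, s')$ is an outcome, $x = x_s$, and $y = x_{s'}$, then $D_T(x_j, y_j) \leq 8 \eps$ for all $j \leq r$.
  \end{enumerate}
\end{lem}
\begin{proof}
  Let $T^\uparrow$ be the family of all sets $\set{b_1 < \dots < b_k}$, $k \geq 0$, for which some $\set{t_1 < \dots < t_k} \in T$ satisfies $t_i \leq b_i$ for all $i$. It contains the singletons and is hereditary. It is also well-founded. Indeed, if $\set{b_1 < b_2 < \cdots}$ were a branch, then the nodes $t \in T$ with $t_i \leq b_i$ for all $i \leq |t|$ would form an infinite, finitely branching tree, and K\"onig's lemma would give a branch of $T$. Fix a rule for $T^\uparrow$ and $\eps$ as in Lemma~\ref{l:rule}.

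  The scheme runs this rule $r$ times in succession. Its leaves are the sets $s = s^1 \cup \dots \cup s^r$, where each $s^j$ is a leaf of the rule and $\min s^{j+1}$ exceeds both $\max s^j$ and $h(a_{s^j})$. Its nodes are the initial segments of these sets, and $x_s = (a_{s^1}, \dots, a_{s^r})$. This is a scheme in $M_r$ satisfying (\ref{i:near:1}). The \emph{weight} of a node is the total mass given to its elements. It lies between $0$ and $r$, and equals $r$ exactly at the leaves. The schedule designates the node of smaller weight, and the first node in case of a tie.

  Let $(s, s')$ be an outcome and let $a$ and $b$ be the $j$-th entries of $x_s$ and $x_{s'}$. For $0 < \theta \leq 1$, let $A(\theta)$ be the least $n$ with $a([1, n]) \geq \theta$, and define $B(\theta)$ from $b$ in the same way. The maps $A$ and $B$ send the Lebesgue measure $\lambda$ to $a$ and $b$. Fix $t \in T$ and let $\Theta$ be the set of $\theta$ for which $A(\theta)$ and $B(\theta)$ lie in different members of $\mcI(t)$. Then
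  \[
    \sum_{I \in \mcI(t)} |a(I) - b(I)| \leq 2 \lambda(\Theta).
  \]

  For $n \in \supp a$, let $n^+$ be the next element of $\supp a$, with $n^+ = \infty$ if there is none. We claim that $B(\theta) < A(\theta)^+$. Write $n = A(\theta)$ and suppose that $n^+$ is finite. Just before $n^+$ was played, the first node had weight $j - 1 + a([1, n]) \geq j - 1 + \theta$. Since it was designated, the second node had at least this weight, and all its elements were smaller than $n^+$. So $b([1, n^+)) \geq \theta$, which proves the claim.

  If $\theta \in \Theta$ and $A(\theta) < B(\theta)$, then $t$ meets $[A(\theta), B(\theta))$. By the claim, $A(\theta)$ belongs to
  \[
    G = \set{n \in \supp a : t \cap [n, n^+) \neq \emptyset}.
  \]
  Write $G = \set{g_1 < \dots < g_l}$. The intervals $[g_i, g_i^+)$ are disjoint and each of them meets $t$, so $t_i < g_{i+1}$ for $i < l$. Hence $\set{g_2, \dots, g_l} \in T^\uparrow$. As $\set{g_1} \in T^\uparrow$ too, $a(G) \leq 2 \eps$. Thus the part of $\Theta$ on which $A < B$ has measure at most $2 \eps$. Exchanging the two nodes gives the same bound for the part on which $B < A$. We conclude that $\lambda(\Theta) \leq 4 \eps$, and (\ref{i:near:2}) follows.
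\end{proof}

\begin{prp}
  \label{p:well-founded}
  If $T \in \Tr$ is well-founded, then $X_T$ does not embed coarsely, and its unit ball does not embed uniformly, into any reflexive Banach space or any stable metric space.
\end{prp}
\begin{proof}
  Let $r \geq 2$ and $c > 0$. Let $F$ be a map with bounded range from the ball of radius $c$ of $X_T$ into a reflexive space or a stable metric space. We first prove that
  \begin{equation}
    \label{eq:moduli}
    \kappa_F(c) \leq 2 \, \omega_F(2^{2-r} c).
  \end{equation}
  By the remark following Theorem~\ref{th:Kalton}, we may assume that the range of $F$ is a relatively weakly compact subset of a Banach space. Define $f$ on $M_r$ by $f(x) = F(c e_x)$ and let $\delta = \omega_F(2^{2-r} c)$.

  Apply Lemma~\ref{l:near} with $8 \eps = 2^{1-r}$. By~\eqref{eq:distance}, every outcome satisfies $\nm{e_{x_s} - e_{x_{s'}}} \leq 2^{2-r}$, and hence $\nm{f(x_s) - f(x_{s'})} \leq \delta$. Proposition~\ref{p:exchange} yields a vector $v$ such that, for every $\eta > 0$, the set
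  \[
    E = \set{x \in M_r : \nm{f(x) - v} < \delta + \eta}
  \]
  belongs to $p_\emptyset$. Pick $x \in E$. By~\eqref{eq:escape} and Lemma~\ref{l:near}~(\ref{i:near:1}), there is $y \in E$ with $\min \supp y_1 > \max \supp x_1$. Now \eqref{eq:far} and~\eqref{eq:distance} give $\nm{c e_x - c e_y} \geq c$, whereas $\nm{f(x) - f(y)} < 2 \delta + 2 \eta$. This proves~\eqref{eq:moduli}.

  A coarse embedding $F$ of $X_T$ is bounded on balls. Applying~\eqref{eq:moduli} to its restrictions with $c = 2^{r-2}$, we obtain $\kappa_F(2^{r-2}) \leq 2 \omega_F(1)$ for all $r$, a contradiction. A uniform embedding $F$ of the unit ball is bounded because the ball is convex. Taking $c = 1$ and letting $r \to \infty$, we obtain $\kappa_F(1) = 0$, again a contradiction.
\end{proof}

\section{The descriptive set-theoretic viewpoint}
\label{sec:dst}

Let $V$ be a $\Q$-vector space of countably infinite dimension. The seminorms on $V$ form a closed subset of $\R^V$. Each of them codes a separable Banach space, its Hausdorff completion, and every separable Banach space has a code (see~\cite{CDDK}, and~\cite{Bos} for the original coding). A property of separable Banach spaces is \emph{coanalytic} if the set of codes of the spaces that have it is coanalytic.

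We take for $V$ the space of finitely supported rational functions on the disjoint union of the sets $M_r$, $r \geq 2$. It does not depend on $T$, and it is dense in every $X_T$. The next lemma completes the proof of Theorem~\ref{th:I:dichotomy}.

\begin{lem}
  \label{l:Borel}
  For every $v \in V$, the function $T \mapsto \nm{v}_{X_T}$ is Borel on $\Tr$.
\end{lem}
\begin{proof}
  For fixed $a, b \in P$, the function $T \mapsto D_T(a, b)$ is a countable supremum of continuous functions. A $1$-Lipschitz function with values in $[-1, 1]$ extends from any subset of $M_j$ to a function of the same kind on $M_j$. So, for a finitely supported $\mu$, the number $|\mu|_j$ depends only on the finitely many distances between points of the support. These distances are positive, and rescaling the test functions shows that the dependence is continuous.
\end{proof}

\begin{thm}
  \label{th:coanalytic}
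  Let $\mathcal{P}$ be a coanalytic property of separable Banach spaces that holds for every space isomorphic to a subspace of an $\ell_1$-sum of finite-dimensional spaces. Then there is a separable Schur space $X$ with $\mathcal{P}$ such that $X$ does not embed coarsely, and its unit ball does not embed uniformly, into any reflexive Banach space or any stable metric space.

  In particular, no coanalytic property is equivalent, among separable Schur spaces, to coarse embeddability into a reflexive space. The same holds for uniform embeddability of the space or of its unit ball.
\end{thm}
\begin{proof}
  By Lemma~\ref{l:Borel}, the set of $T \in \Tr$ for which $X_T$ fails $\mathcal{P}$ is analytic. By Proposition~\ref{p:ill-founded}, it contains only well-founded trees. The set of all well-founded trees is not analytic \cite[27.1]{Kec}, so there is a well-founded $T$ for which $X_T$ has $\mathcal{P}$. Now apply Proposition~\ref{p:well-founded}.

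  For the second assertion, note that subspaces of $\ell_1$-sums of finite-dimensional spaces have the Schur property and are embeddable in all three senses.
\end{proof}

The definition of property~$\mcQ$ involves a quantifier over infinite sets, but Ramsey's theorem removes it.

\begin{lem}
  \label{l:Q-coanalytic}
  Property~$\mcQ$ is coanalytic.
\end{lem}
\begin{proof}
  We claim that the space $X$ coded by a seminorm on $V$ has property~$\mcQ$ if and only if there is $C \in \N$ with the following property:
  \begin{quote}
    for every $k$ and every $1$-Lipschitz map $g \colon [\N]^k \to V$, there are $s, s'$ with $\max s < \min s'$ and $\nm{g(s) - g(s')} \leq C$.
  \end{quote}
  This condition is coanalytic, and it clearly follows from property~$\mcQ$.

  Conversely, assume the condition and let $f \colon [\N]^k \to X$ be a non-constant Lipschitz map. By scaling, we may assume that $\Lip(f) = 1/3$. Choose $g \colon [\N]^k \to V$ within distance $1/3$ of $f$, so that $g$ is $1$-Lipschitz. The condition applies to the restriction of $g$ to $[L]^k$ for every infinite $L$, because the increasing enumeration of $L$ preserves interlacing. By Ramsey's theorem for $2k$-element sets, there is an infinite $L$ such that $\nm{g(s) - g(s')} \leq C$ for all $s, s' \in [L]^k$ with $\max s < \min s'$. Any two members of $[L]^k$ precede a third, so $\diam f([L]^k) \leq 2C + 2/3 = (6C + 2) \Lip(f)$.
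\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:I:test-spaces}]
  Whether $\mcZ_i$ embeds equi-coarsely into $X$ does not change if we replace each member of $\mcZ_i$ by a countable dense subset, and $X$ by $V$. This is therefore an analytic condition on the code of $X$. Let $\mathcal{P}$ say that $X$ has property~$\mcQ$ and that no $\mcZ_i$ embeds equi-coarsely into $X$. By Lemma~\ref{l:Q-coanalytic}, $\mathcal{P}$ is coanalytic. By Lemma~\ref{l:l1-stable} and Theorem~\ref{th:Kalton}, it satisfies the hypothesis of Theorem~\ref{th:coanalytic}.
\end{proof}

Our results do not exclude a characterization by uncountably many conditions, and they do not determine the exact complexity of embeddability. Since reflexivity is coanalytic~\cite{Bos}, the obvious upper bound is $\boldsymbol{\Sigma}^1_2$.

\begin{qst}
  Is the class of separable Banach spaces that embed coarsely into a reflexive space $\boldsymbol{\Sigma}^1_2$-complete?
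\end{qst}

\section{An example: the Schreier tree}
\label{sec:example}

The previous section already yields a well-founded $T$ for which $X_T$ has property~$\mcQ$, but it does not exhibit one. Here we show that the Schreier tree
\[
  \mcS = \set{\emptyset} \cup \set{t \sub \N : 1 \leq |t| \leq \min t},
\]
which is a well-founded member of $\Tr$, will do. The reason is that a map on $[\N]^k$ needs only $2k$ intervals to be analysed, and $\mcS$ provides as many as that sufficiently far out.

\begin{lem}
  \label{l:windows}
  Let $Y$ be a Banach space. For each $s \in [\N]^k$, let $(y_s(n))_n$ be a sequence in $Y$, with $\sup_s \sum_n \nm{y_s(n)} < \infty$, and write $y_s(I) = \sum_{n \in I} y_s(n)$. Suppose that
  \[
    \sum_{I \in \mcI(t)} \nm{y_s(I) - y_{s'}(I)} \leq \delta
  \]
  for all $t \in \mcS$ and all adjacent $s, s'$. Then for every $\eps > 0$ and every infinite $L_0 \sub \N$, there are $t_0 \geq 2$ and an infinite $L \sub L_0$ such that $\nm{y_s((t_0, \infty))} \leq \delta + \eps$ for all $s \in [L]^k$.
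\end{lem}
\begin{proof}
  Let $\nu_s$ be the measure on $\N$ with $\nu_s(\set{n}) = \nm{y_s(n)}$. By a diagonal argument, we may shrink $L_0$ so that the pointwise limits $\nu_u = \lim_{n \in L_0} \nu_{u \cup \set{n}}$ exist, successively, for all $u \sub L_0$ of size $k - 1, k - 2, \dots, 0$. By Fatou's lemma, these are finite measures. Let $\eta = \eps / (2k(k+1))$ and choose $t_0 \geq 2k$ with $\nu_\emptyset((t_0, \infty)) < \eta$. By Ramsey's theorem, it suffices to find one $s$ satisfying the conclusion inside an arbitrary infinite $L \sub L_0$.

  We construct $s, s' \in [L]^k$ in $2k$ steps, adding an element to $s$ at odd steps and to $s'$ at even steps. At step $l$, let $u$ be the part already constructed of the set concerned. Extend it to $u'$ by an element of $L$ that exceeds all those chosen so far and is so large that
  \[
    \sum_{n \leq t_{l-1}} \big| \nu_{u'}(\set{n}) - \nu_u(\set{n}) \big| < \eta.
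  \]
  Then choose $t_l > t_{l-1}$ with $\nu_{u'}((t_l, \infty)) < \eta$.

  The sets $s$ and $s'$ are adjacent, and $t = \set{t_0, \dots, t_{2k-1}}$ belongs to $\mcS$. Let $I_l = (t_{l-1}, t_l]$ for $1 \leq l < 2k$ and $I_{2k} = (t_{2k-1}, \infty)$. For even $l$, the part of $s$ constructed before step $l$ gives $I_l$ mass less than $\eta$, and each later extension of it changes this mass by less than $\eta$. So $\nu_s(I_l) \leq (k + 1) \eta$. In the same way, $\nu_{s'}(I_l) \leq (k + 1) \eta$ for odd $l$. Therefore
  \[
    \nm{y_s((t_0, \infty))}
    \leq \sum_{l \text{ odd}} \big( \nm{y_s(I_l) - y_{s'}(I_l)} + \nu_{s'}(I_l) \big) + \sum_{l \text{ even}} \nu_s(I_l)
    \leq \delta + \eps. \qedhere
  \]
\end{proof}

\begin{prp}
  \label{p:Schreier}
  The space $X_\mcS$ has property~$\mcQ$ with constant $11$.
\end{prp}
\begin{proof}
  Let $f \colon [\N]^k \to X_\mcS$ have Lipschitz constant $\delta > 0$, so that $f$ is bounded, and let $\eps = \delta/5$. Write $f_r(s)$ for the component of $f(s)$ in $X_{\mcS, r}$, with $f_1(s) = 0$. Apply Lemma~\ref{l:windows} to $y_s(n) = f_n(s)$. We obtain $r_0 \geq 2$ and an infinite $L_0$ such that
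  \[
    \sum_{r > r_0} \nm{f_r(s)} \leq \delta + \eps \qquad \text{for all } s \in [L_0]^k.
  \]

  Now let $Y$ be the $\ell_1$-sum of $Y_2, \dots, Y_{r_0}$, and let $y_s(n) = (\Lambda_{\set{n}} f_r(s))_{2 \leq r \leq r_0}$. By Lemma~\ref{l:decomposition}~(\ref{i:dec:1}), $\sum_n \nm{y_s(n)} \leq 2^{r_0} \nm{f(s)}$. By part~(\ref{i:dec:3}) of the same lemma, the hypothesis of Lemma~\ref{l:windows} holds with $4 \delta$ in place of $\delta$. This gives $t_0$ and an infinite $L_1 \sub L_0$ such that $\nm{y_s((t_0, \infty))} \leq 4 \delta + \eps$ for all $s \in [L_1]^k$.

  By Lemma~\ref{l:decomposition}~(\ref{i:dec:2}), the vectors $y_s([1, t_0])$ lie in a bounded subset of a finite-dimensional space. By Ramsey's theorem, there is an infinite $L \sub L_1$ such that those with $s \in [L]^k$ form a set of diameter at most $\eps$. Since $\Lambda_\N$ is isometric, we have, for $s, s' \in [L]^k$,
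  \begin{align*}
    \nm{f(s) - f(s')}
    &\leq \nm{y_s(\N) - y_{s'}(\N)} + 2(\delta + \eps) \\
    &\leq \eps + 2(4 \delta + \eps) + 2(\delta + \eps) = 11 \delta. \qedhere
  \end{align*}
\end{proof}

Propositions~\ref{p:well-founded} and~\ref{p:Schreier} prove Theorem~\ref{th:I:Q} with $X = X_\mcS$. Any maximal $1$-separated subset of $X_\mcS$ is then a countable, uniformly discrete metric space with property~$\mcQ$ that does not embed coarsely into any reflexive Banach space.

\begin{thebibliography}{BLMS21}

\bibitem[AMT98]{AMT}
S.~A. Argyros, S.~Mercourakis, and A.~Tsarpalias, \emph{Convex unconditionality and summability of weakly null sequences}, Israel J. Math. \textbf{107} (1998), 157--193.

\bibitem[Bau14]{Bau}
F.~P. Baudier, \emph{Barycentric gluing and geometry of stable metrics}, arXiv:1409.7738.

\bibitem[BL25]{BL}
F.~P. Baudier and G.~Lancien, \emph{Asymptotic and nonlinear geometries of Banach spaces and their interactions}, arXiv:2512.00817.

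\bibitem[BLMS20]{BLMS}
F.~P. Baudier, G.~Lancien, P.~Motakis, and Th.~Schlumprecht, \emph{Coarse and Lipschitz universality}, arXiv:2004.04806.

\bibitem[BSZ23]{BSZ}
F.~Baudier, Th.~Schlumprecht, and A.~Zs\'ak, \emph{On stability of metric spaces and Kalton's property $Q$}, arXiv:2309.11391.

\bibitem[BT16]{BT}
I.~Ben Yaacov and T.~Tsankov, \emph{Weakly almost periodic functions, model-theoretic stability, and minimality of topological groups}, Trans. Amer. Math. Soc. \textbf{368} (2016), 8267--8294.

\bibitem[Bos02]{Bos}
B.~Bossard, \emph{A coding of separable Banach spaces. Analytic and coanalytic families of Banach spaces}, Fund. Math. \textbf{172} (2002), 117--152.

\bibitem[Bou80]{Bou}
J.~Bourgain, \emph{On separable Banach spaces, universal for all separable reflexive spaces}, Proc. Amer. Math. Soc. \textbf{79} (1980), 241--246.

\bibitem[CDDK22]{CDDK}
M.~C\'uth, M.~Dole\v{z}al, M.~Doucha, and O.~Kurka, \emph{Polish spaces of Banach spaces}, Forum Math. Sigma \textbf{10} (2022).

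\bibitem[Gro52]{Gro}
A.~Grothendieck, \emph{Crit\`eres de compacit\'e dans les espaces fonctionnels g\'en\'eraux}, Amer. J. Math. \textbf{74} (1952), 168--186.

\bibitem[Jam50]{Jam}
R.~C. James, \emph{Bases and reflexivity of Banach spaces}, Ann. of Math. (2) \textbf{52} (1950), 518--527.

\bibitem[Kal04]{Kal04}
N.~J. Kalton, \emph{Spaces of Lipschitz and H\"older functions and their applications}, Collect. Math. \textbf{55} (2004), 171--217.

\bibitem[Kal07]{Kal07}
N.~J. Kalton, \emph{Coarse and uniform embeddings into reflexive spaces}, Q. J. Math. \textbf{58} (2007), 393--414.

\bibitem[Kec95]{Kec}
A.~S. Kechris, \emph{Classical descriptive set theory}, Graduate Texts in Mathematics, vol.~156, Springer, 1995.

\bibitem[KM81]{KM}
J.-L. Krivine and B.~Maurey, \emph{Espaces de Banach stables}, Israel J. Math. \textbf{39} (1981), 273--295.

\bibitem[MS17]{MS}
P.~Motakis and Th.~Schlumprecht, \emph{A metric interpretation of reflexivity for Banach spaces}, Duke Math. J. \textbf{166} (2017), 3001--3084.

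\bibitem[Pt\'a63]{Pta}
V.~Pt\'ak, \emph{A combinatorial lemma on the existence of convex means and its application to weak compactness}, Proc. Sympos. Pure Math., vol.~7, Amer. Math. Soc., 1963, pp.~437--450.

\bibitem[Ray83]{Ray}
Y.~Raynaud, \emph{Espaces de Banach superstables, distances stables et hom\'eomorphismes uniformes}, Israel J. Math. \textbf{44} (1983), 33--52.

\bibitem[Su\'a26]{Sua}
J.~Su\'arez, \emph{Separable $\mathcal{L}_\infty$-spaces with Kalton's property $Q$}, arXiv:2611.12764.

\end{thebibliography}

\end{document}
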